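\documentclass[10pt, leqno]{article}
\usepackage{amssymb, amsmath, amsfonts}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{indentfirst}
\numberwithin{equation}{section}

\newtheorem{statement}{}[section]
\newtheorem{theorem}[statement]{Theorem}
\newtheorem{lemma}[statement]{Lemma}
\newtheorem{proposition}[statement]{Proposition}
\newtheorem{corollary}[statement]{Corollary}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\D{\mathbb D}
\newcommand\B{\mathbb B}
\newcommand\Sp{\mathbb S}
\newcommand\e{{\rm e}}
\newcommand\eps{\varepsilon}
\newcommand\Po{{\mathcal P}}
\newcommand\qed{\hfill $\square$ \par\medskip}
\renewcommand\Re{{\rm Re}\,}

\title{The dimension of pluriharmonic measures\\ on the complex sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent{\bf Abstract.} \emph{We prove that a pluriharmonic measure on the unit sphere of $\C^n$ vanishes on
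every Borel set of Hausdorff dimension less than $2n - 1 - 1/n$. The classical bound $2n - 2$ is thus not sharp
for any $n \geq 2$. We also construct a positive pluriharmonic measure which charges a set of dimension at most
$2n - 1 - c/(n \log^2 n)$. The lower bound rests on a contractivity principle for the level sets of holomorphic
functions in the ball. This principle also reduces the known loss of weight for composition operators on the
Hardy and Bergman spaces of the ball.}

\section{Introduction and notation}

\subsection{Introduction}

A complex measure on the unit sphere $\Sp$ of $\C^n$ is called \emph{pluriharmonic} if its Poisson integral is
pluriharmonic in the ball. For $n = 1$, every measure has this property. For $n \geq 2$, it is a severe
restriction, and the existence of singular positive pluriharmonic measures is equivalent to that of non-constant
inner functions, proved by Aleksandrov \cite{Al1} and L{\o}w \cite{Low}. It is natural to ask how singular such
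a measure can be. Let us set:
\begin{displaymath}
D_n = \inf \{ \dim E \,;\ E \subseteq \Sp \text{ Borel}, \ |\mu| (E) > 0
\text{ for some pluriharmonic } \mu \} \,,
\end{displaymath}
where $\dim$ is the Hausdorff dimension for the Euclidean distance.

A pluriharmonic measure is an average of measures carried by the circles $\T \zeta$, $\zeta \in \Sp$, and these
circles form a manifold of real dimension $2n - 2$. This leads to the bound $D_n \geq 2n - 2$, which goes back
to Forelli \cite{Fo} and Aleksandrov \cite{Al2}. Ayoush and Wojciechowski \cite{AW} recovered it by microlocal
methods, for a larger class of measures. On the torus $\T^n$, the analogous bound $n - 1$ is attained, by the
Haar measure of the subgroup $\{z_1 \cdots z_n = 1\}$. On the sphere, as far as we know, it has remained open
whether $2n - 2$ is the right value. We show that it is not, for any $n \geq 2$, and we find the size of
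$2n - 1 - D_n$ up to a logarithmic factor:
\begin{equation}\label{main}
2n - 1 - \frac{1}{n} \leq D_n \leq 2n - 1 - \frac{c}{n \log^2 n} \,,
\end{equation}
where $c > 0$ is an absolute constant. In particular $D_2 \geq 5/2$.

Our starting point is the contractivity principle of Lef\`evre, Li, Queff\'elec and Rodr\'{\i}guez-Piazza
(\cite{LLQR}, Theorems~3.1 and~3.3): if $F$ has positive real part in the unit disk and $\lambda$ is large
compared with $|F (0)|$, the area of $\{|F| > A \lambda\}$ is at most $C A^{-2}$ times that of
$\{|F| > \lambda\}$. It was extended to the standard weights in \cite{LQR}. The method of \cite{LLQR} is to stop
at the level $\lambda$, to transplant a weak-type estimate to each stopping piece, and to compare the pieces with
the lower level set. We follow this scheme, with two changes. First, the weak-type estimate holds in the ball
with a larger exponent than the one given by slicing. Second, we only ask that $\Re F$ be positive in a
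hyperbolic neighbourhood of a family of radii, which is all that is available for a signed measure. The weak-type
estimate then survives only for bounded $A$. However, an inequality between two level sets can be iterated, and
this is how all the scales are reached.
\medskip

Section~\ref{sec contractivity} contains this principle (Theorem~\ref{contractivity}) and a first application.
MacCluer and Mercer \cite{MM}, and Cima and Mercer \cite{CM}, proved that every composition operator of the ball
maps the Bergman space of weight $\alpha$ into that of weight $\alpha + n - 1$. We replace $n - 1$ by a smaller
number, which is optimal in the limit $\alpha \to \infty$ (Theorem~\ref{composition}).

In Section~\ref{sec dimension}, we prove the lower bound in \eqref{main} (Theorem~\ref{lower}), and deduce that
an inner function takes each unimodular value on a large subset of the sphere (Corollary~\ref{inner}).

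The upper bound is obtained in Section~\ref{sec example} (Theorem~\ref{upper}), by a construction in which the
dependence on $n$ is followed at every step.

\subsection{Notation}

We write $\B$ for the unit ball of $\C^n$, $v$ and $\sigma$ for the normalized measures of $\B$ and $\Sp$,
$\rho (z) = 1 - |z|^2$, and $dv_\beta = \rho^\beta \, dv$ for $\beta > -1$. In Sections~\ref{sec contractivity}
and~\ref{sec dimension}, constants may depend on $n$ and on the exponents.

The following facts can be found in \cite{Ru} and \cite{Zhu}. Let $\varphi_z$ be the involutive automorphism of
$\B$ which exchanges $0$ and $z$. The pseudo-hyperbolic distance is $|\varphi_z (w)|$, and its balls are
$D (z, r) = \varphi_z (r \B)$. One has:
\begin{equation}\label{automorphism}
\rho \big( \varphi_z (w) \big) = \frac{\rho (z) \rho (w)}{|1 - \langle w, z \rangle|^2} \,, \qquad
v_\beta \big( \varphi_z (E) \big)
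= \int_E \Big( \frac{\rho (z)}{|1 - \langle w, z \rangle|^2} \Big)^{n + 1 + \beta} dv_\beta (w) \,.
\end{equation}
For fixed $r < 1$, one has $v_\beta \big( D (z, r) \big) \approx \rho (z)^{n + 1 + \beta}$, and, uniformly for
$w \in D (z, r)$ and $y \in \B$:
\begin{equation}\label{stable}
\rho (w) \approx \rho (z) \,, \qquad |1 - \langle y, w \rangle| \approx |1 - \langle y, z \rangle| \,.
\end{equation}
If $F$ is holomorphic with $\Re F > 0$ in $D (z, R)$, $R \leq 1$, and if $x = |\varphi_z (w)| / R < 1$, Schwarz's
lemma gives:
\begin{equation}\label{Schwarz}
|F (w) - F (z)| \leq \frac{2x}{1 - x} \, \Re F (z) \,, \qquad
\frac{1 - x}{1 + x} \leq \frac{|F (w)|}{|F (z)|} \,,\ \frac{\Re F (w)}{\Re F (z)} \leq \frac{1 + x}{1 - x} \,.
\end{equation}
The invariant Laplacian and gradient are $\tilde\Delta f (z) = \Delta (f \circ \varphi_z) (0)$ and
$\tilde\nabla f (z) = \nabla (f \circ \varphi_z) (0)$. Explicitly,
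$\tilde\Delta = 4 \rho \sum_{j, k} (\delta_{jk} - z_j \bar z_k) \, \partial_j \bar\partial_k$.

The invariant and the Euclidean Poisson integrals of a measure $\mu$ on $\Sp$ are:
\begin{displaymath}
\Po [\mu] (z) = \int_\Sp \frac{\rho (z)^n}{|1 - \langle z, \eta \rangle|^{2n}} \, d\mu (\eta) \,, \qquad
\Po_e [\mu] (z) = \int_\Sp \frac{\rho (z)}{|z - \eta|^{2n}} \, d\mu (\eta) \,.
\end{displaymath}
If one of them, say $u$, is pluriharmonic, they coincide. Indeed, both kernels reproduce $u_r = u (r \, \cdot)$,
and $u_r \sigma \to \mu$ weak-star. Every positive pluriharmonic function is of this form, with $\mu \geq 0$.
Finally, Harnack's inequality for $\mu \geq 0$, $\mu \neq 0$, reads:
\begin{equation}\label{Harnack}
\Big( \frac{1 - R}{1 + R} \Big)^n \leq \frac{\Po [\mu] (w)}{\Po [\mu] (z)} \leq \Big( \frac{1 + R}{1 - R} \Big)^n ,
\qquad w \in D (z, R) \,.
\end{equation}

\section{Contractivity in the ball}\label{sec contractivity}

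\subsection{Level sets}

Throughout this section, $\beta > -1$, and $p > 1$ is defined by:
\begin{equation}\label{exponent}
p \, (p - 1) = (\beta + 1) (\beta + 1 + n) \,.
\end{equation}
For $n = 1$, we get the exponent $p = \beta + 2$ of \cite{LLQR} and \cite{LQR}. For $n \geq 2$, we have
$p > \beta + 2$. Given $K \subseteq \Sp$ and $0 \leq r_0 < 1$, we set:
\begin{displaymath}
\Sigma = \{ r \zeta \,;\ \zeta \in K, \ r_0 \leq r < 1 \} \,, \qquad
\Gamma = \bigcup_{z \in \Sigma} D (z, 1/10) \,.
\end{displaymath}

\begin{theorem}\label{contractivity}
There is a constant $C_0 = C_0 (n, \beta)$ and, for every $A \geq 1$, a radius
$R = R (n, \beta, A) \in [1/2, 1)$, with the following property. Let $K$ and $r_0$ be arbitrary, and let $F$ be
holomorphic in $\B$, with $\Re F > 0$ in $D (z, R)$ for every $z \in \Sigma$. Then, for every $\lambda > 0$ such
that $\lambda \geq \max_{|z| \leq r_0} |F (z)|$:
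\begin{displaymath}
v_\beta \big( \Gamma \cap \{ |F| > A \lambda \} \big)
\leq C_0 \, A^{-p} \, v_\beta \big( \Gamma \cap \{ |F| > \lambda \} \big) \,.
\end{displaymath}
\end{theorem}

Taking $K = \Sp$, $r_0 = 0$, $F = 1/ (1 - \phi)$, $\lambda = 1/h$ and $A = 1/\eps$, we obtain the statement for
pull-back measures.

\begin{corollary}\label{pull-back}
For every holomorphic $\phi \colon \B \to \D$, $0 < h \leq 1 - |\phi (0)|$ and $0 < \eps \leq 1$:
\begin{displaymath}
v_\beta ( \{ |1 - \phi| < \eps h \} ) \leq C_0 \, \eps^p \, v_\beta ( \{ |1 - \phi| < h \} ) \,.
\end{displaymath}
\end{corollary}

\subsubsection{Two lemmas}

Set $\kappa_\beta = 4 (\beta + 1) (\beta + 1 + n)$, so that $\kappa_\beta = 4 p (p - 1)$. The first lemma is a
form of the invariant Green formula.

\begin{lemma}\label{Green}
For every $f \in {\mathcal C}^2 (\overline\B)$:
\begin{displaymath}
\int_\B (\kappa_\beta f - \tilde\Delta f) \, dv_\beta = 4 (n + 1 + \beta)^2 \int_\B f \, dv_{\beta + 1} \,.
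\end{displaymath}
\end{lemma}

\noindent{\bf Proof.} Let $s = n + 1 + \beta$. A direct computation gives:
\begin{displaymath}
\tilde\Delta \rho^s = 4 \rho^s (s^2 |z|^2 - n s) = \kappa_\beta \, \rho^s - 4 s^2 \rho^{s + 1} \,.
\end{displaymath}
Up to a constant factor, $\tilde\Delta$ is the Laplace--Beltrami operator of the Bergman metric, whose volume is
proportional to $\rho^{-n-1} dv$. Apply Green's formula to $f$ and $\rho^s$ in $r \B$. The boundary terms are
$O \big( (1 - r)^{s - n} \big)$, and disappear as $r \to 1$. \qed

The second lemma is the place where the dimension gives a gain. The constant in Schwarz's lemma does not depend
on $n$, whereas $\kappa_\beta$ increases with $n$.

\begin{lemma}\label{weak type}
If $F$ is holomorphic with positive real part in $\B$, then, for all $\lambda > 0$:
\begin{displaymath}
v_\beta ( \{ |F| > \lambda \} ) \leq C \, \big( |F (0)| / \lambda \big)^p \,.
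\end{displaymath}
\end{lemma}

\noindent{\bf Proof.} The function $u = 4 \, \Re \big[ F / (\lambda + F) \big]$ is positive and pluriharmonic,
and $u (0) \leq 4 |F (0)| / \lambda$. Moreover $u \geq 4 |F|^2 / (\lambda + |F|)^2 > 1$ where $|F| > \lambda$. It
is therefore enough to prove that:
\begin{equation}\label{weak u}
v_\beta ( \{ u > 1 \} ) \leq C \, u (0)^p
\end{equation}
for every positive pluriharmonic $u$. By dilation and Fatou's lemma, we may assume that $u$ is positive and
pluriharmonic near $\overline\B$. By \eqref{Schwarz}, $|\tilde\nabla u| \leq 2 u$. Hence, for every
${\mathcal C}^2$ function $\Psi$ on $(0, \infty)$:
\begin{equation}\label{chain}
\tilde\Delta (\Psi \circ u) = \Psi'' (u) \, |\tilde\nabla u|^2 \leq 4 u^2 \max \big( \Psi'' (u), 0 \big) \,.
\end{equation}

1) In particular, $\tilde\Delta u^p \leq \kappa_\beta u^p$. Lemma~\ref{Green}, used with $\beta + 1$ in place of
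$\beta$, gives:
\begin{displaymath}
(\kappa_{\beta + 1} - \kappa_\beta) \int_\B u^p \, dv_{\beta + 1}
\leq 4 (n + 2 + \beta)^2 \int_\B \rho \, u^p \, dv_{\beta + 1} \,.
\end{displaymath}
Choose $\eps = \eps (n, \beta) > 0$ so small that the part of the right-hand side coming from $\{ \rho < \eps \}$
is at most half of the left-hand side. On $\{ \rho \geq \eps \}$, we have $u \leq C u (0)$, by \eqref{Schwarz}.
It follows that $\int_\B u^p \, dv_{\beta + 1} \leq C \, u (0)^p$.

2) Take now $\Psi (x) = x^p / (1 + x)^p$ and $f = \Psi \circ u$. Since
$x^2 \Psi'' (x) = p \, (p - 1 - 2x) \Psi (x) / (1 + x)^2$, inequality \eqref{chain} gives
$\tilde\Delta f \leq \kappa_\beta f / (1 + u)^2$. Thus $\kappa_\beta f - \tilde\Delta f$ is non-negative
everywhere, and is at least $\frac{3}{4} \, 2^{-p} \kappa_\beta$ on $\{ u > 1 \}$. As $f \leq u^p$,
Lemma~\ref{Green} and the first step give \eqref{weak u}. \qed

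\subsubsection{Proof of Theorem~\ref{contractivity}}

We may assume that $A \geq 3$, provided that we take $C_0 \geq 3^p$. By dominated convergence, we can choose
$R \in [1/2, 1)$ such that:
\begin{displaymath}
v_\beta (\B \setminus R \B) + \int_\B \big| R^{2n} \rho (R w)^\beta - \rho (w)^\beta \big| \, dv (w) \leq A^{-p} \,.
\end{displaymath}
If $f$ is holomorphic in $\B$, with $\Re f > 0$ in $R \B$ and $|f (0)| = 2 \lambda$, Lemma~\ref{weak type} applied
to $f (R \, \cdot)$ and a change of variable then give:
\begin{equation}\label{local}
v_\beta ( \{ |f| > A \lambda \} ) \leq C \, A^{-p} \,,
\end{equation}
where $C$ does not depend on $A$. Note also that, by \eqref{Schwarz} with $x \leq 1/5$:
\begin{equation}\label{small ball}
\tfrac{2}{3} \, |F (z)| \leq |F (w)| \leq \tfrac{3}{2} \, |F (z)| \qquad
\text{for } z \in \Sigma, \ w \in D (z, 1/10) \,.
\end{equation}

We now choose the stopping points. Let $X = \{ z \in \Sigma \,;\ |F (z)| = 2 \lambda \}$, and let $(z_j)$ be a
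maximal subset of $X$ whose mutual pseudo-hyperbolic distances are at least $1/10$. The balls $D (z_j, 1/20)$ are
disjoint and, by \eqref{small ball}, contained in $\Gamma \cap \{ |F| > \lambda \}$. Hence:
\begin{equation}\label{pieces}
\sum_j \rho (z_j)^{n + 1 + \beta} \leq C \, v_\beta \big( \Gamma \cap \{ |F| > \lambda \} \big) \,.
\end{equation}

Let $w \in \Gamma$ with $|F (w)| > A \lambda$, say $w \in D (r \zeta, 1/10)$ with $\zeta \in K$ and $r \geq r_0$.
By \eqref{small ball}, $|F (r \zeta)| > 2 \lambda$, whereas $|F (r_0 \zeta)| \leq \lambda$. So there is
$s \in (r_0, r)$ with $s \zeta \in X$, and $s \zeta \in D (z_j, 1/10)$ for some $j$. Since
$|1 - \langle r \zeta, s \zeta \rangle| \leq \rho (s \zeta)$, it follows from \eqref{stable} that $w$ belongs to:
\begin{displaymath}
E_j = \{ y \in \B \,;\ |F (y)| > A \lambda \ \text{ and } \ |1 - \langle y, z_j \rangle| \leq C \rho (z_j) \} \,.
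\end{displaymath}
By \eqref{automorphism}, and by \eqref{local} for $f = F \circ \varphi_{z_j}$:
\begin{displaymath}
v_\beta (E_j) \leq C \, \rho (z_j)^{n + 1 + \beta} \, v_\beta \big( \varphi_{z_j} (E_j) \big)
\leq C \, A^{-p} \rho (z_j)^{n + 1 + \beta} \,.
\end{displaymath}
Summing over $j$ and using \eqref{pieces}, we get the theorem. \qed

\subsection{Composition operators}

For $0 < q < \infty$ and $\alpha > -1$, let ${\mathfrak B}^q_\alpha$ be the space of holomorphic functions in
$L^q (v_\alpha)$, and let ${\mathfrak B}^q_{-1}$ be the Hardy space $H^q (\B)$. By the Carleson embedding theorems
of the ball (\cite{Zhu}, Chapters~2 and~5), the operator $C_\phi f = f \circ \phi$ is bounded from
${\mathfrak B}^q_\alpha$ to ${\mathfrak B}^q_\beta$, $\beta > -1$, if and only if:
\begin{equation}\label{Carleson}
v_\beta ( \{ |1 - \langle \phi, \xi \rangle| < h \} ) \leq C \, h^{n + 1 + \alpha} \qquad
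\text{for all } \xi \in \Sp, \ h > 0 \,.
\end{equation}

\begin{theorem}\label{composition}
Let $n \geq 2$, $\alpha \geq -1$, and let $\beta > -1$ be defined by
$(\beta + 1) (\beta + 1 + n) = (n + \alpha) (n + \alpha + 1)$. Then:

1) $C_\phi \colon {\mathfrak B}^q_\alpha \to {\mathfrak B}^q_\beta$ is bounded for every holomorphic
$\phi \colon \B \to \B$;

2) $\beta < \alpha + n - 1$, and $\beta \leq \alpha + \frac{n - 1}{2} + \frac{n^2 - 1}{8n + 8 \alpha + 4}$;

3) assertion 1) fails if $\beta$ is replaced by any $\beta' \in (-1, \alpha + \frac{n - 1}{2})$.
\end{theorem}

For instance, when $n = 2$, the space $H^q$ is always mapped into ${\mathfrak B}^q_{\sqrt 3 - 2}$, where
\cite{MM} gives ${\mathfrak B}^q_0$.
\medskip

\noindent{\bf Proof.} 1) Here $p = n + 1 + \alpha$. Corollary~\ref{pull-back}, applied to
$\langle \phi, \xi \rangle$ with $h = 1 - |\phi (0)|$, gives \eqref{Carleson}.

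2) With $x = n + \alpha + 1/2$, one has
$\beta - \alpha = \frac{n - 1}{2} + \sqrt{x^2 + (n^2 - 1)/4} - x$. Both inequalities follow, since $x > 1/2$.

3) We use the well-known symbol $\phi (z) = (z_1^2 + \cdots + z_n^2, 0, \ldots, 0)$. For small $h$, the real
sphere $\Sp \cap \R^n$ contains about $h^{-(n - 1)/2}$ points $x$ at mutual distances at least $3 \sqrt h$. The
windows $\{ |1 - \langle z, x \rangle| < h \}$ are disjoint, because $|z - x|^2 < 2h$ in each of them. Their
$v_{\beta'}$-measure is comparable to $h^{n + 1 + \beta'}$, and there:
\begin{displaymath}
\Big| 1 - \sum_j z_j^2 \Big| = \Big| 2 \langle z - x, x \rangle + \sum_j (z_j - x_j)^2 \Big| < 4h \,.
\end{displaymath}
So \eqref{Carleson} for $v_{\beta'}$ forces $\beta' - (n - 1)/2 \geq \alpha$. \qed

\section{Dimension of pluriharmonic measures}\label{sec dimension}

\begin{theorem}\label{lower}
Let $\mu$ be a complex pluriharmonic measure on $\Sp$. Then $|\mu| (E) = 0$ for every Borel set $E$ with
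$\dim E < 2n - 1 - 1/n$.
\end{theorem}

To apply Theorem~\ref{contractivity}, we need regions in which the Poisson integral has a constant sign. They
are provided by a relative Fatou theorem. We include a proof, since the measures are not doubling and one of the
two distances involved is not Euclidean.

\begin{lemma}\label{Fatou}
Let $\nu_1 \neq 0$ and $\nu_2$ be mutually singular finite positive measures on $\Sp$. For $\nu_1$-almost every
$\zeta$:
\begin{displaymath}
\lim_{r \to 1} \frac{\Po [\nu_2] (r \zeta)}{\Po [\nu_1] (r \zeta)}
= \lim_{r \to 1} \frac{\Po_e [\nu_2] (r \zeta)}{\Po_e [\nu_1] (r \zeta)} = 0 \,.
\end{displaymath}
\end{lemma}

\noindent{\bf Proof.} Up to a factor depending only on $r$, each kernel is comparable to
$\big( t + d (\zeta, \eta) \big)^{-b}$, where $d$ is a distance on $\Sp$. In the first case,
$d = |1 - \langle \zeta, \eta \rangle|^{1/2}$, $t = \sqrt{1 - r}$ and $b = 4n$. In the second,
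$d = |\zeta - \eta|$, $t = 1 - r$ and $b = 2n$. Denoting the $d$-balls by $B (\zeta, s)$, we must compare:
\begin{displaymath}
I_i (t) = \int_\Sp \frac{d\nu_i (\eta)}{(t + d (\zeta, \eta))^b}
= b \int_0^\infty \frac{\nu_i \big( B (\zeta, s) \big)}{(t + s)^{b + 1}} \, ds \,, \qquad i = 1, 2 \,.
\end{displaymath}

A ball of radius $s$ which meets the set $\{ \zeta \,;\ I_1 (0) \leq H \}$ has $\nu_1$-measure at most
$H (2s)^b$. Since $\Sp$ is covered by $o (s^{-b})$ such balls, this set is $\nu_1$-negligible. Hence
$I_1 (t) \to \infty$ as $t \to 0$, for $\nu_1$-almost every $\zeta$.

Fix $\eps > 0$, a compact set $Z$ with $\nu_2 (Z) = 0$, and an open set $O \supseteq Z$. Consider the points
$\zeta \in Z$ for which $\nu_2 \big( B (\zeta, s) \big) > \eps \, \nu_1 \big( B (\zeta, 5s) \big)$ for arbitrarily
small $s$. By the $5r$-covering lemma, they form a set of outer $\nu_1$-measure at most $\nu_2 (O) / \eps$, which
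is as small as we wish. Countably many such sets $Z$ carry $\nu_1$. So, for $\nu_1$-almost every $\zeta$, we have
$\nu_2 \big( B (\zeta, s) \big) \leq \eps \, \nu_1 \big( B (\zeta, 5s) \big)$ for all small $s$, and therefore
$I_2 (t) \leq 5^b \eps \, I_1 (t) + O (1)$. It remains to let $\eps \to 0$ along a sequence. \qed

\noindent{\bf Proof of Theorem~\ref{lower}.} The real and imaginary parts of $\mu$ are pluriharmonic, so we may
assume that $\mu = \mu^+ - \mu^-$ is real. By symmetry, we only consider $\mu^+$, and we assume that
$\mu^+ \neq 0$. Fix $\delta > 1/n$. By the mass distribution principle, it is enough to show that, for
$\mu^+$-almost every $\zeta$:
\begin{equation}\label{Frostman}
\mu^+ ( \{ \eta \,;\ |\eta - \zeta| < h \} ) = O (h^{2n - 1 - \delta}) \qquad \text{as } h \to 0 \,.
\end{equation}
Let $u = \Po [\mu] = \Re F$, with $F$ holomorphic, and $u^\pm = \Po [\mu^\pm]$.
\smallskip

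1) \emph{Choice of the parameters.} By \eqref{exponent}, $(\beta + 1) / (p - 1) = p / (\beta + 1 + n)$, and this
tends to $1/n$ as $\beta \to -1$. We can thus fix $\beta$ and $1 < q < q' < p$ such that:
\begin{equation}\label{choice}
\theta := \delta \, (q - 1) - (\beta + 1) > 0 \,.
\end{equation}
Next, fix $A > 1$ with $C_0 A^{-p} \leq A^{-q'}$, and let $R$ be given by Theorem~\ref{contractivity}. For
$r_0 < 1$, let $K$ be the closed set of those $\zeta \in \Sp$ for which:
\begin{displaymath}
u^- (r \zeta) \leq \frac{1}{2} \Big( \frac{1 - R}{1 + R} \Big)^{2n} u^+ (r \zeta) \qquad
\text{for } r_0 \leq r < 1 \,.
\end{displaymath}
By Lemma~\ref{Fatou}, $K$ increases to a set of full $\mu^+$-measure as $r_0 \to 1$. So we may fix $r_0$, and
prove \eqref{Frostman} almost everywhere on $K$.
\smallskip

2) \emph{Iteration.} By \eqref{Harnack}, we have $u \geq u^+ / 2 > 0$ in $D (z, R)$, for every $z \in \Sigma$.
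Let $\lambda_0 = 1 + \max_{|z| \leq r_0} |F (z)|$. Theorem~\ref{contractivity}, applied at the levels
$\lambda_0, A \lambda_0, A^2 \lambda_0, \ldots$, gives
$v_\beta ( \Gamma \cap \{ |F| > A^k \lambda_0 \} ) \leq A^{- k q'} v_\beta (\B)$ for every $k$. Since $q < q'$:
\begin{equation}\label{integrable}
\int_\Gamma |F|^q \, dv_\beta < \infty \,.
\end{equation}

3) \emph{Radial growth.} For $h \leq \min (1/2, 1 - r_0)$, put $r = 1 - h$ and
$Y_h = \{ \zeta \in K \,;\ u (r \zeta) > h^{-\delta} \}$. Let $(\zeta_j)$ be a maximal subset of $Y_h$ such that
$|1 - \langle \zeta_i, \zeta_j \rangle| \geq h$ for $i \neq j$, and let $z_j = r \zeta_j$. For $i \neq j$:
\begin{displaymath}
|1 - \langle z_i, z_j \rangle|^2 \geq (1 - r^2)^2 + r^4 h^2 \geq \tfrac{65}{64} \, (1 - r^2)^2 \,,
\end{displaymath}
so that $|\varphi_{z_i} (z_j)| \geq 1/9$, by \eqref{automorphism}. The balls $D (z_j, 1/20)$ are hence disjoint
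subsets of $\Gamma$. The sets $V_j = \{ \eta \in \Sp \,;\ |1 - \langle \eta, \zeta_j \rangle| < h \}$ cover
$Y_h$, and the invariant Poisson kernel at $z_j$ is at least $(4h)^{-n}$ on $V_j$. Using \eqref{small ball}, we
get:
\begin{align*}
\mu^+ (V_j) & \leq C \, h^n u^+ (z_j) \leq 2C \, h^n u (z_j) \leq 2C \, h^{n + \delta (q - 1)} |F (z_j)|^q \\
& \leq C' h^\theta \int_{D (z_j, 1/20)} |F|^q \, dv_\beta \,.
\end{align*}
By \eqref{integrable}, $\mu^+ (Y_h) = O (h^\theta)$. In view of \eqref{choice} and the Borel--Cantelli lemma,
$\mu^+$-almost every $\zeta \in K$ satisfies $u \big( (1 - h) \zeta \big) \leq h^{-\delta}$ for all small $h$ of
the form $2^{-k}$.
\smallskip

4) \emph{Euclidean balls.} We also have $u = \Po_e [\mu^+] - \Po_e [\mu^-]$. By Lemma~\ref{Fatou}, for
$\mu^+$-almost every $\zeta$ and $h$ small enough:
\begin{displaymath}
\mu^+ ( \{ |\eta - \zeta| < h \} ) \leq C \, h^{2n - 1} \Po_e [\mu^+] \big( (1 - h) \zeta \big)
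\leq 2C \, h^{2n - 1} u \big( (1 - h) \zeta \big) \,.
\end{displaymath}
This gives \eqref{Frostman} for $h = 2^{-k}$, and then for all $h$. \qed

\begin{corollary}\label{inner}
Let $\phi$ be a non-constant inner function in $\B$. For every $\xi \in \T$, the set of points of $\Sp$ at which
$\phi$ has radial limit $\xi$ has dimension at least $2n - 1 - 1/n$.
\end{corollary}

\noindent{\bf Proof.} The positive pluriharmonic function $u = (1 - |\phi|^2) / |\xi - \phi|^2$ is the Poisson
integral of a measure $\mu \neq 0$, the Clark measure of $\phi$ at $\xi$ (see \cite{AD}). This measure is
singular, because $u$ has radial limit $0$ almost everywhere. By Lemma~\ref{Fatou} with $\nu_1 = \mu$ and
$\nu_2 = \sigma$, we have $u (r \zeta) \to \infty$, hence $\phi (r \zeta) \to \xi$, for $\mu$-almost every
$\zeta$. Now apply Theorem~\ref{lower}. \qed

\section{A pluriharmonic measure of small dimension}\label{sec example}

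In this section $n \geq 2$, the constants $c$ and $C$ are absolute, and norms are taken on $(\Sp, \sigma)$.

\begin{theorem}\label{upper}
There are a pluriharmonic probability measure $\mu$ on $\Sp$ and a Borel set $E$ such that $\mu (E) > 0$ and
$\dim E \leq 2n - 1 - c / (n \log^2 n)$.
\end{theorem}

We add successive corrections of high frequency, whose size is proportional to the real part already
constructed. This idea comes from the constructions of inner functions and from Doubtsov's pluriharmonic Riesz
products \cite{Do}. Here the ratio of two successive frequencies has to stay bounded, by a power of $n$.

Two auxiliary results are needed. The first is a version of the theorem of Ryll and Wojtaszczyk \cite{RW}, whose
constant is exponentially small in $n$. Its proof uses \v{S}id\'ak's inequality in the manner of Gluskin
\cite{Gl}.

\begin{proposition}\label{RW}
For every $M \geq 1$, there is a homogeneous polynomial $Q$ of degree $M$ with $\| Q \|_\infty \leq 1$ and
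$\| Q \|_2^2 \geq \gamma := c / (n \log n)$.
\end{proposition}

Let us say that $(F, N)$ is \emph{admissible} if $N \geq 1$ is an integer, $F$ is a polynomial of degree at most
$N$, and $\Re F (z) > 0$ for $|z| < 1 + 1/N$.

\begin{proposition}\label{correction}
Let $(F, N)$ be admissible and $W = \Re F$. Let $Q$ be a homogeneous polynomial of degree $M$ with
$\| Q \|_\infty \leq 1$, and assume that $\eps := 56 \, n \sqrt{N / M} \leq 1$. Then there is a polynomial $G$,
whose homogeneous parts have degrees between $M - N$ and $M + N$, such that:
\begin{displaymath}
|G - W Q| \leq \eps \, W \quad \text{on } \Sp \,.
\end{displaymath}
Moreover, both pairs $(F \pm G / 100, \, M + N)$ are admissible.
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{upper}.} Fix an integer $L \leq C n^4$ such that
$\eps^2 := 56^2 n^2 / L \leq \gamma / 8$, and let $N_k = (L + 1)^k$.
\smallskip

1) Starting from $F_0 = 1$, we construct admissible pairs $(F_k, N_k)$ with $F_k (0) = 1$. Assume that $F_k$ is
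known, and let $W_k = \Re F_k$, so that $\int W_k \, d\sigma = 1$. Take $Q$ of degree $M = L N_k$ as in
Proposition~\ref{RW}. The mean of $\int W_k \, (\Re Q \circ U)^2 \, d\sigma$ over the unitary group is
$\| Q \|_2^2 / 2$. After a rotation, we may thus assume that $\int W_k (\Re Q)^2 \, d\sigma \geq \gamma / 2$. Let
$G_k$ be given by Proposition~\ref{correction}, and set $F_{k + 1} = F_k \pm G_k / 100$, the sign being chosen so
that $\pm \int \Re G_k \, \log W_k \, d\sigma \geq 0$.

On $\Sp$, write $W_{k + 1} = (1 + g) W_k$. Then:
\begin{displaymath}
|g| \leq 1/50 \,, \qquad \int g \, W_k \, d\sigma = 0 \,, \qquad
10^4 g^2 \geq \tfrac{1}{2} (\Re Q)^2 - \eps^2 \,.
\end{displaymath}
Since $(1 + g) \log (1 + g) \geq g + g^2 / 3$, our choice of sign gives:
\begin{displaymath}
\int W_{k + 1} \log W_{k + 1} \, d\sigma - \int W_k \log W_k \, d\sigma
\geq \frac{1}{3} \int g^2 \, W_k \, d\sigma \geq \frac{10^{-4}}{3} \cdot \frac{\gamma}{8} \,.
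\end{displaymath}
As $k = \log N_k / \log (L + 1)$, there is hence $\delta \geq c / (n \log^2 n)$ such that, for all $k$:
\begin{equation}\label{entropy}
\int W_k \log W_k \, d\sigma \geq 6 \, \delta \log N_k \,.
\end{equation}

2) Let $\zeta \in \Sp$. The function $\lambda \mapsto G_j (\lambda \zeta) / \lambda^{N_j}$ is a polynomial. Its
modulus is at most $2 W_j (\lambda \zeta)$ on $\T$, hence in $\D$. Therefore:
\begin{displaymath}
\big| W_{j + 1} (r \zeta) / W_j (r \zeta) - 1 \big| \leq r^{N_j} / 50 \,, \qquad 0 \leq r < 1 \,.
\end{displaymath}
So $(W_j)$ converges locally uniformly to a positive pluriharmonic function $u$, with $u (0) = 1$. Let $\mu$ be
its boundary measure, and $r_k = 1 - 1 / N_k$. Since $\sum_{j \geq k} r_k^{N_j} < 1$, we have
$u (r_k \zeta) \geq W_k (r_k \zeta) / 2$. Moreover, $W_k (r_k \zeta) \geq W_k (\zeta) / 3$, by \eqref{Schwarz} in
the ball of radius $1 + 1 / N_k$, where $x \leq 1/2$. Using \eqref{entropy}, we get:
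\begin{displaymath}
\int u_{r_k} \log u_{r_k} \, d\sigma \geq \frac{1}{6} \int W_k \log^+ (W_k / 6) \, d\sigma - 1
\geq \delta \log N_k - 2 \,.
\end{displaymath}

3) By the symmetry of the Euclidean Poisson kernel and Jensen's inequality:
\begin{displaymath}
\int u_r \log u_r \, d\sigma = \int \Po_e [(\log u_r) \, \sigma] (r \zeta) \, d\mu (\zeta)
\leq \int \log u (r^2 \zeta) \, d\mu (\zeta) \,.
\end{displaymath}
Now $u (r_k^2 \zeta) \leq 2 N_k$, by \eqref{Schwarz}, so the functions $\log u (r_k^2 \zeta) / \log N_k$,
$k \geq 1$, are at most $2$. By Fatou's lemma, their upper limit has $\mu$-integral at least $\delta$. The set
$E$ where this upper limit exceeds $\delta / 2$ therefore satisfies $\mu (E) > 0$.

Let $s = 2n - 1 - \delta / 2$. If $\mu ( \{ |\eta - \zeta| < h \} ) = O (h^s)$ at some point $\zeta$, then
$u (r \zeta) = \Po_e [\mu] (r \zeta) = O \big( (1 - r)^{- \delta / 2} \big)$, so that $\zeta \notin E$. Hence the
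upper $s$-density of $\mu$ is infinite at every point of $E$. The $s$-dimensional Hausdorff measure of $E$ is
then zero (\cite{Ma}, Theorem~6.9), and $\dim E \leq s$. \qed

In the two remaining proofs, we write $z = (z_1, z')$ and $e_1 = (1, 0)$. If $f$ is entire in $\C^{n - 1}$ and
$|f (z')| \leq H \e^{a |z'|^2}$, Cauchy's estimate on the sphere $|z'|^2 = m / (2a)$ bounds its homogeneous part
of degree $m \geq 1$:
\begin{equation}\label{Cauchy}
|f_m (z')| \leq H \, (2 \e a / m)^{m/2} \, |z'|^m \,.
\end{equation}
If $Q = \sum_m z_1^{M - m} Q_m (z')$ is homogeneous of degree $M$, we have
$|Q (1, z')| \leq \| Q \|_\infty \, \e^{M |z'|^2 / 2}$. Thus:
\begin{equation}\label{Qm}
|Q_m (z')| \leq \| Q \|_\infty \, (\e M / m)^{m/2} \, |z'|^m \,, \qquad m \geq 1 \,.
\end{equation}

\noindent{\bf Proof of Proposition~\ref{RW}.} Let $Z$ be a maximal $1 / (6 \sqrt M)$-separated subset of $\Sp$
for the pseudo-distance $(1 - |\langle \zeta, \eta \rangle|^2)^{1/2}$. A ball of radius $t \leq 1$ has measure
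$t^{2n - 2}$, so $|Z| \leq (144 M)^{n - 1}$. The space of homogeneous polynomials of degree $M$ has dimension
$d \geq M^{n - 1} / (n - 1)!$. Hence $|Z| \leq (144 n)^{n - 1} d$.

Every $Q$ in this space satisfies $\| Q \|_\infty \leq 2 \max_Z |Q|$. Indeed, we may assume that
$\| Q \|_\infty = |Q (e_1)| = 1$. Some $\eta \in Z$ has $|\eta'|^2 \leq 1 / (36 M)$, and \eqref{Qm} gives
$|Q (\eta)| \geq 35/36 - \sum_{m \geq 1} (\e / 36)^{m/2} \geq 1/2$.

Take now $Q = d^{-1/2} \sum_i g_i q_i$, where $(q_i)$ is an orthonormal basis and the $g_i$ are independent
standard complex Gaussian variables. Each $Q (\eta)$ is then a standard complex Gaussian variable. Define $t$ by
$\e^{t^2} = 4 (144 n)^{n - 1}$. \v{S}id\'ak's inequality \cite{Si} states that
${\mathbb P} (\max_i |X_i| \leq t) \geq \prod_i {\mathbb P} (|X_i| \leq t)$ for every centered real Gaussian
vector $(X_i)$. So the real and imaginary parts of all the $Q (\eta)$, $\eta \in Z$, are bounded by $t$ with
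probability at least:
\begin{displaymath}
(1 - \e^{- t^2})^{2 |Z|} \geq \exp (- 4 |Z| \, \e^{- t^2}) \geq \e^{-d} \,.
\end{displaymath}
On the other hand, ${\mathbb P} ( \| Q \|_2^2 \leq 1/8 ) \leq (d/8)^d / d! \leq (\e / 8)^d < \e^{-d}$. Some $Q$
therefore has $\| Q \|_2^2 > 1/8$ and $\| Q \|_\infty^2 \leq 8 t^2 \leq C \, n \log n$, and we normalize it. \qed

\noindent{\bf Proof of Proposition~\ref{correction}.} 1) \emph{Local estimates.} Apply \eqref{Schwarz} in the
ball of radius $1 + 1/N$. Since $2x / (1 - x) \leq 4 / (1 - x^2)$, formula \eqref{automorphism} gives, for
$\zeta, \eta \in \Sp$:
\begin{equation}\label{local F}
|F (\eta) - F (\zeta)| \leq 4 \, W (\zeta) \, \big| 1 + N (1 - \langle \eta, \zeta \rangle) \big|^2 \,.
\end{equation}
To carry such bounds outside the ball, let $f$ be a polynomial of one variable, of degree at most $m$, with
$|f (\lambda)| \leq H \, |1 + N (1 - \tau \lambda)|^2$ on $\T$, where $0 \leq \tau \leq 1$. The maximum principle
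for $f (\lambda) \, \lambda^{-m} \big( 1 + N (1 - \tau / \lambda) \big)^{-2}$ in $|\lambda| \geq 1$ yields:
\begin{equation}\label{outside}
|f (\Lambda)| \leq H \, \Lambda^m \big( 1 + N (1 - \tau / \Lambda) \big)^2 \,, \qquad \Lambda \geq 1 \,.
\end{equation}
Write $(1, z') = \Lambda \eta$, with $\eta \in \Sp$ and $\Lambda^2 = 1 + |z'|^2$. Taking
$f (\lambda) = F (\lambda \eta) - F (e_1)$ and $\tau = 1 / \Lambda$, we obtain:
\begin{displaymath}
|F (1, z') - F (e_1)| \leq 4 \, W (e_1) \, (1 + |z'|^2)^{N/2} (1 + N |z'|^2)^2
\leq 4 \, W (e_1) \, \e^{3 N |z'|^2} \,.
\end{displaymath}
By \eqref{Cauchy}, the homogeneous parts $F^{(m)}$ of $z' \mapsto F (1, z')$ satisfy:
\begin{equation}\label{Fm}
|F^{(m)} (z')| \leq 4 \, W (e_1) \, (6 \e N / m)^{m/2} \, |z'|^m \,, \qquad m \geq 1 \,.
\end{equation}

2) \emph{A holomorphic substitute for $\overline F Q$.} Let
$[f, g] = \sum_\alpha \alpha! \, f_\alpha \overline{g_\alpha}$ be the Fischer product of two polynomials, which
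is unitarily invariant. Let $F_j$ now denote the homogeneous part of degree $j$ of $F$, and $F_j^\ast$ the adjoint
of the multiplication by $F_j$. This operator is obtained from $F_j$ by conjugating the coefficients and
replacing $z$ by $\partial$. We set:
\begin{displaymath}
G^\ast = \sum_{j = 0}^N \frac{(M - j)!}{M!} \, F_j^\ast Q \,, \qquad G = \frac{F Q + G^\ast}{2} \,.
\end{displaymath}
The degrees are as stated. The construction commutes with unitary changes of variables, so it is enough to
estimate $G$ at $e_1$. For $|\alpha| = m \leq j$:
\begin{displaymath}
\partial_1^{\, j - m} \partial_{z'}^\alpha Q \, (e_1) = \frac{(M - m)!}{(M - j)!} \, \partial_{z'}^\alpha Q_m \,.
\end{displaymath}
Summing over the monomials of $F$, we find:
\begin{displaymath}
G^\ast (e_1) = Q (e_1) \, \overline{F (e_1)} + \sum_{m = 1}^N \frac{(M - m)!}{M!} \, [Q_m, F^{(m)}] \,.
\end{displaymath}
On homogeneous polynomials of degree $m$ in $\C^{n - 1}$, the Fischer product is the scalar product of $L^2$ of
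the unit sphere, multiplied by $(n - 2 + m)! / (n - 2)! \leq (n m)^m$. Also $(M - m)! / M! \leq (2 / M)^m$, since
$m \leq N \leq M/2$. By \eqref{Qm} and \eqref{Fm}, the term of index $m$ has modulus at most:
\begin{displaymath}
4 \, W (e_1) \, \big( 2 \e \sqrt 6 \; n \sqrt{N / M} \, \big)^m \leq 4 \, W (e_1) \, (\eps / 4)^m \,.
\end{displaymath}
The sum of these bounds is at most $2 \eps \, W (e_1)$. Hence $|G - W Q| \leq \eps \, W$ on $\Sp$.
\smallskip

3) \emph{Admissibility.} Let $\Lambda = 1 + 1 / (M + N)$ and $\zeta \in \Sp$, and note that $N / M < 10^{-4}$. By
\eqref{local F}, for $\lambda \in \T$:
\begin{displaymath}
|G (\lambda \zeta)| \leq 2 \, W (\lambda \zeta) \leq 10 \, W (\zeta) \, |1 + N (1 - \lambda)|^2 \,.
\end{displaymath}
So \eqref{outside} gives $|G (\Lambda \zeta)| \leq 10 \, \e \, (1 + N / M)^2 \, W (\zeta) \leq 30 \, W (\zeta)$.
On the other hand, $W (\Lambda \zeta) \geq W (\zeta) / 2$, by \eqref{Schwarz} in the ball of radius $1 + 1/N$,
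where $x \leq N / M$. Thus $\Re (F \pm G / 100) > 0$ on the sphere of radius $\Lambda$, and hence inside it. \qed

\noindent{\bf Remarks.}

1) We have not determined the exact value of $D_n$ for any $n \geq 2$. One logarithm in \eqref{main} comes from
Proposition~\ref{RW}, and the other from the ratio $L$ of successive frequencies. We do not know whether
$n \, (2n - 1 - D_n)$ is bounded below.

2) Theorem~\ref{composition} identifies the optimal loss of weight, namely $(n - 1)/2$, only in the limit
$\alpha \to \infty$. Its value for a given $\alpha$ remains to be found.

\end{document}
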